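\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Perm}{Perm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathfrak X}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Conductors of Function Fields among the Values of a Form}
\author{Claude}
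\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group generated by a conjugacy class. Let $F$ be a form over $\F_q[t]$, of any degree and in at least three variables, that defines a smooth (or just normal) hypersurface. For every large fixed $q$ prime to $|G|$ we count, with a power saving, the $G$-extensions of $\F_q(t)$ whose conductor is a value of $F$, and those ramified at a single prime that is a value of $F$. The statistics predicted by Malle, Cohen--Lenstra and Boston--Markin thus persist in sets containing an arbitrarily small power of the total number of conductors.

We deduce this from a homological stability theorem for Hurwitz spaces restricted to the values of $F$, which we prove directly in positive characteristic. The proof combines the weak Lefschetz theorem, a degeneration to tuples with common roots, and a theorem of Landesman--Levy.
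\end{abstract}

\maketitle

\section{Introduction}

\subsection{Homological Stability in Thin Families}

Let $G$ be a finite group and $R$ a conjugacy class that generates it. The braid group $B_N$ acts on $R^N$, its $i$th generator replacing $(g_i,g_{i+1})$ by $(g_{i+1},g_i^{g_{i+1}})$. In characteristic prime to $|G|$, each orbit $\Omega$ of generating tuples defines a connected cover $\Hur_\Omega$ of the space $\Conf^N$ of monic squarefree polynomials of degree $N$. Completing a program begun in \cite{EVW}, Landesman and Levy \cite{LL1} showed that $\Hur_\Omega$ and $\Conf^N$ have the same rational homology in degrees up to a constant multiple of $N$.

This determines the number of $G$-extensions of conductor $f$ on average over all $f$. To average over a sparse set of conductors, one has to restrict the cover to a subvariety of $\Conf^N$ of small dimension. We show that the theorem survives restriction to the values of a form.

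\begin{defn}
Let $K$ be a field, and let $F\in K[t][x_1,\dots,x_m]$ be homogeneous of degree $d\ge1$ in $m\ge3$ variables. We call $F$ \emph{normal} if its coefficients have no common factor and the hypersurface $F=0$ in $\P^{m-1}$ over $\overline{K(t)}$ is a normal scheme.
\end{defn}

An example is $x_1^d+x_2^d+x_3^d$, for any $d$ invertible in $K$. Let $e=\deg_tF$ and $N=dn+e$. Denote by $\P_n$ the projective space of $m$-tuples $x$ of polynomials in $t$ of degree at most $n$. Let $U_n\subset\P_n$ be the affine open set on which $F(x)$ is squarefree of degree $N$. Sending $x$ to the monic multiple $f_x$ of $F(x)$ defines a map $U_n\to\Conf^N$, whose source has dimension about $(m/d)N$. We write $\Perm_N$ for the local system given by the permutation action on the roots.

\begin{thm}\label{main}
There is an $\varepsilon>0$, depending only on $G,d,m$, with the following property. Let $F$ be a normal form over $\overline{\F}_p$ with $p\nmid|G|$, let $n$ be large, and let $\Omega\subset R^N$ be an orbit of generating tuples. Then for all $k\ge0$ and $i<\varepsilon n$ the map
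\[
H^i(U_n,\wedge^k\Perm_N)\longrightarrow H^i(U_n\times_{\Conf^N}\Hur_\Omega,\wedge^k\Perm_N)
\]
is an isomorphism. The coefficients are $\Q_\ell$, for any $\ell$ large in terms of $N$, $G$ and $p$.
\end{thm}

Some hypothesis on the singularities of $F$ is needed. Take Zariski's sextic $F=F_3^2-4F_2^3$, with $F_2,F_3$ general ternary forms of degrees $2$ and $3$. Every squarefree value of $F$ comes with the cubic cover $T^3-3F_2T+F_3=0$, so for $G=S_3$ the conclusion fails already when $i=0$. Polynomials of this kind are a standard source of unusually large class groups; see \cite{KL}.

\subsection{Arithmetic Applications}

Let $G$ be nontrivial, and let $q$ be a prime power coprime to $|G|$ such that $R$ is closed under $q$th powers. We use the family $\mathcal E_q^R(G;N)$ of Ellenberg and Shusterman \cite{ES}. It consists of the regular Galois extensions $L/\F_q(t)$, with an isomorphism of the Galois group onto $G$, that split completely at infinity, have inertia generators in $R$, and have conductor $f_L$ of degree $N$. The conductor is the product of the ramified primes. Put
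\[
a(f)=\#\{L\in\mathcal E_q^R(G;\deg f):f_L=f\}.
\]
The set $\mathcal E_q^R(G;N)$ is the set of $\F_q$-points of a Hurwitz scheme, whose geometric components are the $\Hur_\Omega$ for tuples with product $1$. Let $c_N$ be the number of these components that are defined over $\F_q$. It is bounded, and for large $q$ it is asymptotically the mean of $a(f)$ over $\Conf^N(\F_q)$, by \cite{LL1}.

Let $\mathcal A_n$ be the set of $x\in\F_q[t]^m$ with entries of degree at most $n$ for which $F(x)$ is squarefree of degree $N$. In the statements below, $F$ is a normal form over $\F_q$. The constants $q_0$ and $\delta>0$ depend only on $G,d,m$, and implied constants may also depend on $q$ and $F$.

\subsubsection*{Squarefree values}

\begin{thm}\label{count}
For $q>q_0$, as $n\to\infty$ we have $\#\mathcal A_n\gg q^{mn}$ and
\[
\sum_{x\in\mathcal A_n}a(f_x)=c_N\,\#\mathcal A_n+O(q^{(m-\delta)n}).
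\]
\end{thm}

Only $O(X^{m/d})$ of the $X=q^N$ monic polynomials of degree $N$ occur here. The results of \cite{EVW,LL1,LL2,ES}, and the sharper error terms of \cite{Ma1,Ma2}, concern all conductors, or all conductors with a given factorization behavior. We know of no earlier asymptotic along the values of a smooth form with $d>m$ for any nonabelian $G$, even for $S_3$.

\begin{cor}\label{CL}
Let $A$ be a finite abelian group of odd order. Let $q$ be odd and large in terms of $|A|,d,m$, with $q(q-1)$ prime to $|A|$. As $n\to\infty$ with $N$ even, the mean over $x\in\mathcal A_n$ of the number of surjections $\operatorname{Cl}(\F_q[t,\sqrt{f_x}])\to A$ tends to $1/|A|$.
\end{cor}

This is the moment that Cohen and Lenstra predict for real quadratic fields.

\subsubsection*{Irreducible values}

For monic $h$, let $\rho(h)$ be the proportion of tuples $x$ modulo $h$ with $h\mid F(x)$. Let $\rho_\infty$ be the proportion of points of $\F_q^m$ at which the coefficient of $t^e$ in $F$ vanishes. For $q>d$ the product over monic irreducibles
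\[
\mathfrak S(F)=(1-\rho_\infty)\prod_P\frac{1-\rho(P)}{1-q^{-\deg P}}
\]
converges to a positive number.

\begin{thm}\label{prime}
For $q>q_0$, as $n\to\infty$ we have
\[
\sum_{\substack{x\in\mathcal A_n\\ f_x\ \mathrm{irreducible}}}a(f_x)=c_N\,\mathfrak S(F)\,\frac{q^{m(n+1)}}{N}+O(q^{(m-\delta)n}),
\qquad
\sum_{x\in\mathcal A_n}a(f_x)\mu(f_x)=O(q^{(m-\delta)n}).
\]
\end{thm}

For linear $F$ the first formula is the quantitative Boston--Markin theorem of \cite{ES}. As a nonlinear example, fix $j\geq 2$ and $d$, and let $q$ be large and prime to $j!\,d$. Then $\F_q(t)$ has infinitely many $S_j$-extensions ramified at one prime only, that prime being a sum of three $d$th powers. The proof includes the Bateman--Horn count of the prime values of $F$. For one-variable polynomials such counts were obtained in \cite{En} as $q\to\infty$, and in \cite{SS} for quadratics when $q$ is a large power of an odd prime.

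Our method does not reach binary forms or inhomogeneous polynomials. As in \cite{LL1,ES}, the size of $q$ has to depend on $G$.

\subsection{Geometry Meets Topology}

The cohomology of $U_n$ is not that of a braid group, and we have no comparison isomorphism with characteristic zero. What we use is that a common root of $x_1,\dots,x_m$ can be placed anywhere without disturbing the other roots of $F(x)$. A small perturbation turns such a \emph{base point} into a cluster of branch points.

The proof plays two facts against each other. First, low degree cohomology can be recovered from the neighborhoods of loci with many base points at \emph{fixed} positions. This follows from weak Lefschetz and a computation of $H^0$ alone. It is a geometric counterpart of \cite[Theorem 1.1.1]{ES}, where vanishing of $H_0$ forces vanishing in a linear range. Second, once the base points are allowed to \emph{move}, they form a configuration space, and topology shows that a class can remember only the conjugacy types of the clusters. A class that depends only on the clusters in $J$, compatibly for all large sets $J$ of clusters, then depends on none of them, much as in a zero--one law.

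Several ingredients have precedents. Perverse sheaves were used to obtain vanishing ranges for sums over $\F_q[t]$ by Sawin \cite{Sa}. Constant tuples $(g,\dots,g)$ are the stabilizing operators of \cite{EVW,LL1}, and their differences also appear in \cite{Wen}. Our Betti number bound adapts Katz's method \cite{Ka2} and the degeneration argument of Wan--Zhang \cite{WZ}. Treating small and large exterior powers separately, in order to detect primes, follows \cite{ES}.

Section~\ref{s:van} collects three general vanishing statements. Section~\ref{s:spaces} describes $U_n$ and its Hurwitz covers locally, and Section~\ref{s:betti} bounds their Betti numbers. Section~\ref{s:braids} contains the topology. We prove Theorem~\ref{main} in Section~\ref{s:base}, and the arithmetic results in Section~\ref{s:arith}.

\section{Homological Vanishing}\label{s:van}

Until Section~\ref{s:arith}, varieties are over $\Bbbk=\overline\F_p$. Coefficients are in $\Lambda=\F_\ell$ unless stated otherwise. The prime $\ell\ne p$ is chosen after $n$, larger than the orders of all the finite sets and groups over which we average.

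\subsection{Linear Sections}

Say that a constructible complex $K$ has \emph{depth} at least $w$ if $K[w]\in{}^pD^{\ge0}$. We use the following facts from \cite[\S\S4.1--4.2]{BBD}. A local system on a smooth variety of dimension $w$ has depth at least $w$. Lower bounds on depth are preserved by finite homotopy limits. Depth drops by at most $c$ under $R\pi_*$ if the fibers of $\pi$ have dimension at most $c$, and under restriction to a locus locally cut out by $c$ equations. If $K$ has depth at least $w$ on $W$, then $H^i_\Theta(W,K)=0$ for closed $\Theta$ and $i<w-\dim\Theta$. If moreover $W$ is affine, then $H^i_c(W,K)=0$ for $i<w$.

\begin{lem}\label{lef}
Let $W$ be projective, let $\pi\colon W\to\P^k$ be a morphism, and let $K$ have depth at least $w$ on $W$. Let $Z$ be the preimage of a linear subspace of codimension $c$, and let $\Theta\subset W$ be closed. Suppose that $\Theta$ and the fibers of $\pi$ have dimension at most $w-c-r$, and that the stalks of $K$ on $Z\setminus\Theta$ lie in degrees at least $r$. Then $H^i(W,K)=0$ for $i<r$.
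\end{lem}

\begin{proof}
Let $i<r$. The complex $R\pi_*K$ has depth at least $c+r$. Hyperplanes have affine complements, so $c$ successive restrictions to hyperplanes are injective on $H^i$. By proper base change, $H^i(W,K)$ embeds in $H^i(Z,K)$. As $K|_Z$ has depth at least $w-c$, this group embeds in $H^i(Z\setminus\Theta,K)=0$.
\end{proof}

\subsection{Cubes}

Let $J\mapsto A_J$ be a diagram of complexes indexed by the subsets of a finite set $I$, with maps $A_J\to A_{J'}$ for $J\subset J'$. Our diagrams come from diagrams of schemes and sheaves, and are made strict by Godement resolutions. Let $\tfib_JA$ be the homotopy fiber of $A_J\to\holim_{J'\supsetneq J}A_{J'}$. If $A$ is the tensor product of arrows $A_j\to A'_j$, then
\begin{equation}\label{tensor}
\tfib_JA=\bigotimes_{j\in J}A'_j\otimes\bigotimes_{j\notin J}\operatorname{fib}(A_j\to A'_j).
\end{equation}

\begin{lem}\label{cube}
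Let $\PP$ be an upward closed collection of subsets of $I$. If $\tfib_JA$ lies in degrees greater than $r$ for all $J\notin\PP$, then $A_\emptyset\to\holim_\PP A$ is an isomorphism on $H^i$ for $i<r$.
\end{lem}

\begin{proof}
If $J$ is maximal outside $\PP$, the fiber of $\holim_{\PP\cup\{J\}}A\to\holim_\PP A$ is $\tfib_JA$. Add subsets one at a time. The limit over all subsets is $A_\emptyset$.
\end{proof}

\subsection{Configurations with Twisted Coefficients}

\begin{lem}\label{totaro}
Let $V$ be a local system on a punctured plane $\Sigma$ with $H^0(\Sigma,V)=0$. Then $V^{\boxtimes s}$ has no cohomology in degrees below $s/2$ on the space of $s$ ordered distinct points of $\Sigma$.
\end{lem}

\begin{proof}
Use the Leray spectral sequence of the inclusion into $\Sigma^s$, as in \cite{To}. Its term $E_2^{a,c}$ is a sum of copies of $H^a$ of diagonals $\Sigma^{s-c}$, indexed by partitions of $\{1,\dots,s\}$ into $s-c$ parts. If the partition has $u$ singletons then $c\ge(s-u)/2$, and by K\"unneth the summand vanishes unless $a\ge u$.
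\end{proof}

\section{Spaces and Sheaves}\label{s:spaces}

\subsection{Hurwitz Spaces near Collisions}\label{collide}

Let $\Pi_N$ be the image of $B_N$ in $\Sym(R^N)\times S_N$. Since $p\nmid|G|$, the corresponding Galois cover of $\Conf^N$ is finite \'etale over the Witt ring of $\Bbbk$; see \cite{RW} and \cite[\S7]{EVW}. We regard representations of $\Pi_N$ as local systems on $\Conf^N$ and on $U_n$.

Over ordered configuration space this cover is tame along the Fulton--MacPherson boundary, which has relative normal crossings. Normalize $\P^N=\Sym^N\P^1$ in the cover. By Abhyankar's lemma and tame specialization \cite[XIII]{SGA1}, the components of the collision strata, their incidences, and their inertia and decomposition groups are the same over $\Bbbk$ as over $\C$. This remains so if we also record the Hurwitz covers attached to individual clusters of roots. The following two descriptions, evident over $\C$, therefore hold over $\Bbbk$, compatibly with each other.

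\begin{itemize}
\item[(a)] Near a divisor $\sum v_\alpha\alpha$, the space $\P^N$ is \'etale locally $\prod\Sym^{v_\alpha}\P^1$, and $\Conf^N$ is a product of open subsets of the factors. The local monodromy on $R^N=\prod R^{v_\alpha}$ and on the roots factors through the product of their local fundamental groups. A factor with $\alpha\ne\infty$ acts on its own strands only, through the full group $\Pi_{v_\alpha}$. The factor at $\infty$ conjugates the entries at the other points simultaneously.

\item[(b)] Consider the divisors having multiplicity exactly $b$ at labeled finite points $a_j$, $j\in J$. On a henselian neighborhood of this locus the monodromy consists of \emph{cabled} braids, which move $|J|$ blocks of $b$ consecutive strands as units and braid within each block. A subspace stable under cabled braids thus defines a local system there. If the braids within blocks act trivially, it extends across the locus where the other roots are distinct and finite. Its restriction to that locus is the corresponding local system on colored configuration space, and it lifts to characteristic zero.
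\end{itemize}

The same normal crossings compactifications show that such local systems have the same cohomology over $\Bbbk$ and over $\C$ on configuration spaces of a punctured line; see \cite[Proposition 7.7]{EVW} and \cite[\S4.1]{ES}.

\subsection{Values of a Form}

Fix a normal form $F$ over $\Bbbk$, and put $D=\dim\P_n$. Call $a\in\Bbbk$ \emph{good} if $F(a;\cdot)$ defines a normal hypersurface. All but finitely many $a$ are good.

We view $F(x)$ as a binary form of degree $N$. Its \emph{singular part} is the part of its divisor supported at multiple roots and at $\infty$. Let $\Theta_n\subset\P_n$ be the closed set where $F(x)=0$ or the singular part has degree greater than $n/2$.

\begin{lem}\label{codim}
For a nonzero binary form $h$ of degree $v\le n+1$, the condition $h\mid F(x)$ has codimension at least $v/d$ in $\P_n$. For $n\ge2$ the codimension of $\Theta_n$ is at least $n/(4d)$.
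\end{lem}

\begin{proof}
Jets of total length at most $n+1$ are independent, so for the first claim we may take $h=(t-a)^v$, in a coordinate at the point in question. After a linear change of variables, the coefficient of $x_1^d$ in $F$ is a unit at $a$. Fix $x_2,\dots,x_m$ and factor $F$ as a polynomial in $x_1$ over $\overline{\Bbbk((t-a))}$. Then $x_1$ agrees to order $v/d$ with one of the $d$ roots, which gives the claim.

If $a$ is good and $v\ge2$, the codimension is also at least $2$: the first two conditions are independent at smooth points of the cone $F(a;\cdot)=0$. A root of multiplicity at least $v\ge2$ at a variable good point therefore costs at least $\max(2,v/d)-1\ge v/(2d)$. At each of the finitely many other points of $\P^1$, multiplicity $v$ costs at least $v/d$. For $x\in\Theta_n$, the form $F(x)$ vanishes on a divisor of degree between $n/2$ and $n/2+2$ with no simple finite point. Adding the costs gives the second claim.
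\end{proof}

For $\alpha\in\P^1$ and $v_\alpha\ge1$ put
\[
Y_\alpha=\{(h,y): h\text{ monic of degree }v_\alpha,\ y\in(\Bbbk[t]/h)^m,\ F(y)\equiv0\bmod h\},
\]
using the coordinate $1/t$ if $\alpha=\infty$. Let $Y_\alpha^\circ$ be the open subset on which the roots of $h$ are distinct and different from $\infty$.

\begin{lem}\label{chart}
Let $x\notin\Theta_n$, and let $\sum v_\alpha\alpha$ be the singular part of $F(x)$. An \'etale neighborhood of $x$ in the affine cone over $\P_n$ maps smoothly to $\prod Y_\alpha$. Under this map the $h_\alpha$ are the local factors of the value of $F$, and $U_n$ is the preimage of $\prod Y_\alpha^\circ$.
\end{lem}

\begin{proof}
By Hensel's lemma, the space of tuples $(x',(h_\alpha))$ with $h_\alpha\mid F(x')$ is \'etale over the cone near $(x,((t-\alpha)^{v_\alpha}))$. Send such a tuple to $(h_\alpha,x'\bmod h_\alpha)_\alpha$. As $\sum v_\alpha\le n+1$, the Chinese remainder theorem shows that this is an affine space bundle wherever the $h_\alpha$ are coprime.
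\end{proof}

\subsection{Local Monodromy}

The next lemma is where normality and $m\ge3$ are essential.

\begin{lem}\label{full}
In Lemma~\ref{chart}, let $n\ge3$ and let $\alpha$ be good. The local fundamental group of $Y_\alpha^\circ$ at the image of $x$ surjects onto $\Pi_{v_\alpha}$.
\end{lem}

\begin{proof}
Put $v=v_\alpha$. Let $X$ be the completion of the cone at $x$, and let $S$ be the completion of $\Sym^v\A^1$ at $(t-\alpha)^v$. Let $\bar S$ be the normalization of $S$ in the $\Pi_v$-cover. It is irreducible by \S\ref{collide}(a). The map $X\to S$ factors through $Y_\alpha$, so it suffices to show that $\bar X=X\times_S\bar S$ is irreducible.

The local scheme $\bar X$ is finite over $X$. It is cut out by $v$ equations in the completed product of $X$ and $\bar S$, which is irreducible of dimension $\dim X+v$. So all its components have dimension $\dim X$. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, it stays connected after removing any closed subset of codimension at least $2$. It remains to see that $\bar X$ is normal outside such a subset.

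At a good point $a$, the singular locus of the cone $F(a;\cdot)=0$ has codimension at least $3$ in $\A^m$. Passing through it at some point near $\alpha$ is thus a condition of codimension at least $2$ on $X$. Away from this condition, so is having a triple root or two double roots near $\alpha$. At the remaining points of the discriminant there is a single double root, and $X$ maps smoothly to the corresponding factor $\Sym^2\A^1$. By \S\ref{collide}(a) the cover $\bar S$ is locally pulled back from a normal cover of that factor. Hence $\bar X$ is normal there.
\end{proof}

\section{Coarse Bounds on Cohomology}\label{s:betti}

\subsection{An Exponential Bound}

\begin{prop}\label{betti}
There is a constant $C=C(d,m)$ such that, for $n\ge\max(e,1)$ and every representation $V$ of $\Pi_N$ over $\Q_\ell$, we have $\sum_j\dim H^j(U_n,V)\le C^n\dim V$.
\end{prop}

\begin{proof}
Only $j\le D$ contributes. By Deligne's weak Lefschetz theorem \cite[Appendix]{Ka1}, $H^j(U_n,V)$ embeds in $H^j$ of the section of $U_n$ by a generic $j$-plane. Lift this plane and $F$ to the Witt ring. We obtain a smooth affine scheme $\mathcal U$ of relative dimension $j$, to which $V$ extends, with special fiber $\mathcal U_s$ and generic fiber $\mathcal U_\eta$.

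Gabber's affine Lefschetz theorem \cite[XV]{ILO} gives $H^{j+2}(\mathcal U,V)=0$. By the Gysin sequence, $H^j(\mathcal U_s,V)(-1)$ is then a quotient of
\[
H^{j+1}(\mathcal U_\eta,V)=H^1(\operatorname{Gal}(\bar\eta/\eta),H^j(\mathcal U_{\bar\eta},V)).
\]
So its dimension is at most that of $H^j(U,V)$, where $U$ is $\mathcal U_{\bar\eta}$ viewed over $\C$. Up to homotopy, $U$ is obtained from a generic hyperplane section $U'$ by attaching $j$-cells \cite{HL}. Hence $\dim H^j(U,V)\le|\chi(U)-\chi(U')|\dim V$.

It remains to bound $\chi(U)$ and $\chi(U')$ exponentially. Requiring $F(x)$ to be monic replaces these spaces by $d$-sheeted covers. The identity $(1+u)^{-1}=(1-u)\prod_{i\ge1}(1+u^{2^i})$, applied at each root, shows that for monic $f\in\C[t]$
\[
\mathbf 1_{\mathrm{squarefree}}(f)=\sum_{f=h_0h_1^2h_2^4\cdots}(-1)^{\deg h_1+\deg h_2+\cdots},
\]
with all $h_i$ monic. Each Euler characteristic is therefore a signed sum, over at most $2^N$ choices of degrees, of Euler characteristics of the affine varieties
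\[
F(x)=f_0,\qquad f_i=h_if_{i+1}^2\quad(i\ge0).
\]
Here $x$ lies in a linear space, the $f_i$ are monic, and $\deg f_i\le N/2^i$. These varieties are defined by equations of degree at most $\max(d,3)$ in $O_{d,m}(n)$ variables, so the Milnor--Thom bound completes the proof.
\end{proof}

\section{Braid Orbits}\label{s:braids}

In this section $G$ is nonabelian. (If $G$ is abelian then $|R|=1$, and Theorem~\ref{main} is trivial.)

\subsection{Blocks}

Let $S$ be a conjugacy-closed generating subset of a finite group $H$. Its structure group $\Gamma_S$ has generators $[s]$, $s\in S$, and relations $[s']^{-1}[s][s']=[s^{s'}]$. The kernel of $\Gamma_S\to H$ is central. Each conjugacy class in $S$ gives a degree map $\Gamma_S\to\Z$, and the common kernel of these maps is finite. We use the Conway--Parker theorem in the form of \cite[Theorem 3.1]{Wo}: for a suitable $b_0$, taking products gives a bijection from the braid orbits of generating tuples with at least $b_0$ entries in each class onto the elements of $\Gamma_S$ with all degrees at least $b_0$.

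Put $\Gamma=\Gamma_R$, and let $Q$ be the finite kernel of the degree map $\Gamma\to\Z$. Since $\Gamma=\langle[g]\rangle Q$ for each $g\in R$, the group $Q$ is transitive on $R$. Let $C_1,\dots,C_\nu$ be the orbits of $\Gamma$ on $Q$ under conjugation.

Fix a power $M>1$ of $|G|$ such that $b=dM$ is at least the constant $b_0$ for $R$. Then $\zeta=[g]^b$ is central, and hence independent of $g\in R$. For $\gamma\in Q$ and $g\in R$ define $B_b$-invariant vectors in $\Lambda[R^b]$ by
\[
u_\gamma=\text{the average of the generating tuples with product }\gamma\zeta,\qquad w_g=(g,\dots,g).
\]

\begin{defn}
Suppose that some strands are grouped into blocks of $b$ consecutive strands, each block having a color $c\in\{1,\dots,\nu\}$. Call the other strands \emph{free}. A \emph{standard vector} is a tensor product with an element of $R$ on each free strand, and with either $u_\gamma$, $\gamma\in C_c$, or a difference $w_g-w_{g'}$ on each block of color $c$. Its \emph{outer monodromies} are the elements $[g]$ on the free strands and the products $\gamma\zeta$ or $\zeta$ of the blocks. Its \emph{outer group} is the subgroup of $G$ generated by their images.
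\end{defn}

Cabled braids take standard vectors to standard vectors. They preserve the outer group and the product of the outer monodromies.

\begin{lem}\label{span}
There is a $v_0$ such that the following holds for every color $c$ and every $v\ge v_0$. In the coinvariants $\Lambda[R^v]_{B_v}$, each tuple $\tau$ is a linear combination of standard vectors having a single block, of color $c$, and having outer groups that contain the group generated by $\tau$.
\end{lem}

\begin{proof}
Some $g$ occurs more than $b|R|$ times in $\tau$. So $\tau$ is braid equivalent to $w_g^{\otimes|R|}\otimes\tau'$, where $\tau'$ contains $g$ and generates the same group as $\tau$. Replace the factors $w_g$ one at a time by the $w_{g'}$, $g'\in R$. Up to braiding, each replacement changes the vector by a standard vector of the required kind. The resulting tuple generates $G$. By Conway--Parker it equals $u_\gamma\otimes\tau''$ in the coinvariants, where $\gamma\in C_c$ and $\tau''$ generates $G$.
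\end{proof}

\subsection{Punctured Planes}\label{punctured}

Let $\Sigma$ be the plane with finitely many punctures, each of one of three kinds:
\begin{itemize}
\item a \emph{root} carries a label $g\in R$ and has monodromy $[g]\in\Gamma$;
\item a \emph{ghost} carries a label $g\in R$ and has trivial monodromy;
\item a \emph{frozen point} carries a label $\gamma\in Q$ and has monodromy $\gamma$.
\end{itemize}
Assume that there is at least one root. Consider configurations in $\Sigma$ of $k_c$ moving points of each color $c$, unordered within each color. A moving point of color $c$ carries a label in $C_c$, which is also its monodromy. Braids act on labelings by the usual rule: at a crossing, one label is conjugated by the monodromy of the other strand.

The labelings whose monodromies have a prescribed product in $\Gamma$ form a finite cover $\XX$ of the configuration space. Replacing each label by its $Q$-conjugacy class gives a quotient cover $\bar\XX$, in which the labels of roots and ghosts disappear.

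If all $k_c$ are positive, the monodromies of any labeling generate $\Gamma$. Indeed, the subgroup $H$ that they generate satisfies $HQ=\Gamma$ and meets every $C_c$. So it meets every conjugacy class of $Q$, and contains $Q$ by Jordan's lemma.

\begin{lem}\label{pizero}
If all $k_c$ are large in terms of $G$, then $\pi_0(\XX)\to\pi_0(\bar\XX)$ is bijective.
\end{lem}

\begin{proof}
The $Q$-classes of the frozen labels are locally constant on $\bar\XX$. So it suffices to connect any two labelings for which these classes agree. Order the strands so that the moving points come first and are followed by a root, the first puncture.

Carrying a moving point around the first puncture shifts its $Q$-class by a generator of $\Gamma/Q$, and leaves the labels of the other punctures unchanged. We can thus \emph{balance} a labeling, meaning that the number of moving points in each $Q$-class takes a prescribed large value. The moving labels then generate $Q$. By Conway--Parker, their braid orbit is determined by their product in the structure group $\Gamma_Q$, and the last few of them can be chosen at will.

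Now take the last moving point past the intermediate punctures, around a given puncture, and back. Among the punctures, this changes only the label of the given one, and conjugates it by an element of $Q$ that we are free to choose. Alternating this with balancing, we make the two labelings agree at all punctures, treating the first puncture last. Let $g$ be the label of the first puncture, and let $\beta,\beta'\in\Gamma_Q$ be the products of the moving labels. Then $\beta^{-1}\beta'$ has bounded degrees, so it lies in a finite set depending only on $G$. It has trivial image in $Q$ and total degree zero in each color.

Let $y$ be the automorphism of $\Gamma_Q$ induced by conjugation by $[g]$. Let $K$ be generated by the $\eta^{-1}\eta^y$, where $\eta\in\Gamma_Q$ has image in $Q$ commuting with $[g]$. This subgroup is central and $y$-stable. We may take $\eta$ to be a positive word, after multiplying it by a power of $\prod_{\gamma\in Q}[\gamma]^{|Q|}$. Carrying final points with product $\eta$ around the first puncture preserves $g$ and multiplies $\beta$ by $\eta^{-1}\eta^y$. Boundedly many such moves and their inverses keep all degrees large. It is therefore enough to prove that $\beta^{-1}\beta'\in K$.

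The group $E=(\Gamma_Q/K)\rtimes\Z$, with $\Z$ generated by $y$, surjects onto $\Gamma$ by $[\gamma]\mapsto\gamma$ and $y\mapsto[g]$. By the definition of $K$, every element of $E$ whose image commutes with $[g]$ commutes with $y$. Hence the kernel is central, and the conjugacy class of $y$ maps bijectively onto $R$. The inverse bijection extends to a section $\Gamma\to E$, so $E$ is the product of $\Gamma$ and an abelian group. The element $\beta^{-1}\beta'$ is trivial in $\Gamma$ and in $E^{\mathrm{ab}}=\Z^\nu\times\Z$, so it is trivial in $E$.
\end{proof}

We recall \cite[Theorem 1.4.6]{LL2}. Let $\mathfrak c$ be a finite rack with a connected component $\mathfrak c_1$. Let $G_1$ be the group of permutations of $\mathfrak c$ generated by $\mathfrak c_1$, and let $\mathfrak c/\mathfrak c_1$ be the rack of $G_1$-orbits. Let $Z$ be a component of the Hurwitz space of tuples that generate $\mathfrak c$ and have $n_1$ entries in $\mathfrak c_1$. Let $Z'$ be its image in the Hurwitz space of $\mathfrak c/\mathfrak c_1$. Then $Z\to Z'$ is an isomorphism on $H_i(-,\Z[1/|G_1|])$ for $n_1>A_0i+A_1$. The constants $A_0,A_1$ depend only on $|\mathfrak c_1|$ and the largest order of an element of $\mathfrak c_1$ acting on $\mathfrak c$.

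That paper also treats punctured surfaces. We need a range independent of the punctures, and deduce it from the statement just quoted.

\begin{prop}\label{mix}
There is an integer $A=A(G)$ such that, if $r\ge1$ and all $k_c\ge Ar$, then $H_i(\XX,\Lambda)\to H_i(\bar\XX,\Lambda)$ is an isomorphism for $i\le r$.
\end{prop}

\begin{proof}
Let $s$ be the number of punctures. The pure braid group $PB_s$ acts on the finite group $H_*(\XX,\Lambda)$. By the congruence subgroup property of $PB_s$ \cite{McR}, the kernel of this action contains the stabilizer of a tuple in $H^s$, for some finite group $H$.

Fix a labeling, and attach the entries of this tuple to the punctures as second labels. Give each puncture a color of its own, and let the punctures move as well. Second labels conjugate one another and do not interact with first labels. The colored labels then generate a finite rack $\mathfrak c$, and our labeling determines a component $Z$ of its Hurwitz space. Since the monodromies generate $\Gamma$, each $C_c$ is a connected component of $\mathfrak c$. It acts on $\mathfrak c$ through $Q$.

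Apply the quoted theorem to $C_1$, then to the image of $C_2$, and so on. All constants are bounded in terms of $|Q|$. We find that $Z\to Z'$ is an isomorphism on $H_i(-,\Lambda)$ for $i\le r$, where $Z'$ is obtained by reducing first labels modulo $Q$-conjugacy. Write the direct image of $\Lambda$ under this finite cover as $\Lambda\oplus V$. Then $H_i(Z',V)=0$ for $i\le r$.

Both spaces fiber over the cover of the ordered configuration space of the punctures that is defined by the second labels. By Lemma~\ref{pizero} and the choice of $H$, the fibers are corresponding components of $\XX$ and $\bar\XX$, and the monodromy on their homology is trivial. In the Serre spectral sequence, the lowest nonzero homology group of $V$ on the fiber therefore survives to $H_*(Z',V)$. So its degree exceeds $r$.
\end{proof}

\section{Base Points}\label{s:base}

Put $r=\lfloor\varepsilon_1n\rfloor$, where $\varepsilon_1>0$ is small in terms of $G,d,m$, and let $n$ be large. Until \S\ref{large} we assume that $G$ is nonabelian and $k\le r$. By Conway--Parker, $\Omega$ consists of all generating tuples with some product $z\in\Gamma$.

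Let $I$ be a set with $(A+5)r$ elements of each color, and let $C(j)$ denote the orbit $C_c$ for the color $c$ of $j$. For $J\subset I$, write $\mathrm S(J)$ for the group of color preserving permutations of $J$. Put
\[
\PP=\{J\subset I:|I\setminus J|\le2r\}.
\]
Enlarge $v_0$ so that $v_0\ge M$. We take $\varepsilon_1\le1/(20d)$ so small that
\begin{equation}\label{budget}
m(M+v_0)|I|+r+1\le n/(8d).
\end{equation}

\subsection{Tubes}

For $\lambda\in\Bbbk^m$ put
\[
\Delta(a,y)=F(a;y)\cdot\operatorname{disc}_T F\bigl(a;(T^M-\lambda_1)y_1,\dots,(T^M-\lambda_m)y_m\bigr),
\]
the discriminant being taken in degree $b$. This is homogeneous in $y$. A general line meets a reduced hypersurface transversally and $p\nmid M$, so we can fix $\lambda$ with $\Delta\ne0$. Fix also distinct good points $a_j^0$, $j\in I$, with $\Delta(a_j^0,\cdot)\ne0$.

Let $W(a,s)$ be the diagonal matrix with entries $(t-a)^M-\lambda_is^M$. For $J\subset I$ put
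\[
X_J=\P_{n-M|J|}\times(\A^1\times\A^1)^J,
\]
with coordinates $(x,(a_j,s_j)_{j\in J})$. Multiplying $x$ by $W(a_j,s_j)$ gives commuting maps $X_J\to X_{J\setminus\{j\}}$, and in particular a map $X_J\to\P_n$. Consider the open set where the $a_j$ are distinct and all $\Delta(a_j,x(a_j))$ are nonzero. It is affine if $J\ne\emptyset$. Let $S_J$ be its closed subset where all $s_j$ vanish, and let $X_J^h$ be the henselization along $S_J$. The \emph{tube} $T_J\subset X_J^h$ is the preimage of $U_n$. For $J=\emptyset$ we mean $S_\emptyset=X_\emptyset^h=\P_n$ and $T_\emptyset=U_n$.

Since $S_J$ maps into $S_{J'}$ for $J'\subset J$, the tubes form an $\mathrm S(I)$-equivariant diagram over $U_n$. Imposing $a_j=a_j^0$ gives $X_J^0$, $S_J^0$, and a diagram of fixed tubes $T_J^0\subset T_J$.

On $X_J^h$ the value of $F$ has a cluster of $b$ roots near each $a_j$. Substitute $t=a_j+s_jT$ and divide by $s_j^b$. As $\Delta\ne0$, Hensel's lemma shows that the discriminant of this cluster is a unit times $s_j^{b(b-1)}$. By \S\ref{collide}(b), the monodromy on $T_J$ is cabled, with blocks indexed by $J$.

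Let $\MM_J\subset\Lambda[\Omega]$ be spanned by the standard vectors with outer group $G$ and product $z$. Define
\[
\MM_J\longrightarrow\bar\MM_J=\bigotimes_{j\in J}\Lambda[C(j)/Q],
\]
where $C(j)/Q$ is the set of $Q$-conjugacy classes in $C(j)$. A standard vector whose blocks are the $u_{\gamma_j}$ goes to the tensor product of the classes of the $\gamma_j$, and the other standard vectors go to zero. The map is surjective by Conway--Parker. A cabled braid conjugates each $\gamma_j$ by an element whose degree depends only on the braid, so the kernel $\KK_J$ is stable under cabled braids.

For $J'\subset J$ we have $\MM_J\subset\MM_{J'}$. This inclusion induces the map $\bar\MM_J\to\bar\MM_{J'}$ given by augmentation on the omitted factors. Let $E_J\subset\wedge^k\Perm_N$ be the $k$th exterior power of the span of the free strands, and put
\[
\bar\LL_J=(\bar\MM_J\otimes E_J)^\vee\ \subset\ \LL_J=(\MM_J\otimes E_J)^\vee.
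\]
These are diagrams of local systems on the tubes. For $J=\emptyset$ the inclusion induces the map of Theorem~\ref{main}, with coefficients in $\Lambda$.

For a local system $V$ on $T_J$, let $\Psi V$ be the restriction to $S_J$ of its derived direct image on $X_J^h$. As $V$ descends to an \'etale neighborhood of $S_J$, the complex $\Psi V$ is constructible, of depth at least $\dim S_J$. By the affine analog of proper base change \cite{Ga}, we have $R\Gamma(T_J,V)=R\Gamma(S_J,\Psi V)$. The same holds for the fixed tubes.

\subsection{Fixed Base Points}

\begin{prop}\label{fixed}
For $V=\LL$ and for $V=\bar\LL$, the map
\[
R\Gamma(U_n,V_\emptyset)\longrightarrow\holim_{J\in\PP}R\Gamma(T_J^0,V_J)
\]
is an isomorphism on $H^i$ for $i<r$.
\end{prop}

\begin{proof}
Let $A_J$ be the derived direct image of $\Psi V_J$ under the immersion $S_J^0\to\P_n$. These complexes form a diagram on $\P_n$, and have depth at least $D-mM|I|$. By Lemma~\ref{cube}, we must show that $R\Gamma(\P_n,\tfib_JA)$ lies in degrees greater than $r$ for $J\notin\PP$.

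Let $Z\subset\P_n$ be the linear subspace of tuples divisible by $\prod_{j\in I}(t-a_j^0)^{v_0}$. It has codimension $mv_0|I|$. By \eqref{budget} and Lemmas~\ref{lef} and~\ref{codim}, it suffices to show that the stalk of $\tfib_JA$ at each $x\in Z\setminus\Theta_n$ lies in degrees greater than $r$. We do this by writing the diagram of stalks as a successive extension of tensor products of arrows.

\emph{The spaces.} Take the chart of Lemma~\ref{chart} at $x$. Each $a_j^0$ occurs in the singular part, with some multiplicity $v_j\ge v_0$. Call the corresponding factor $Y_j$, and put
\[
Y_j'=\{(s,h,y):y\in(\Bbbk[t]/h)^m,\ (h,W(a_j^0,s)y)\in Y_j\}\longrightarrow Y_j.
\]
For any $J\subset I$, the pullback of the chart to $X_J^0$ maps to the product in which $Y_j$ is replaced by $Y_j'$ for $j\in J$. The coordinate $y$ on $Y'_j$ is obtained by applying the matrices indexed by $J\setminus\{j\}$ to the tuple and reducing modulo $h$. These matrices are invertible modulo $h$, and the singular part has degree at most $n/2\le n-M|J|$. So the proof of Lemma~\ref{chart} shows that this map is smooth. The maps are compatible as $J$ varies. Moreover, $S_J^0$ is defined by conditions on the individual factors $Y_j'$, namely $s=0$ and $\Delta(a_j^0,y(a_j^0))\ne0$. (On $s=0$ the factor $h$ vanishes at $a_j^0$, so $y(a_j^0)$ makes sense.)

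\emph{The coefficients.} By \S\ref{collide}(a), the monodromy factors through the product of the local fundamental groups. By transfer, we may pass to a finite cover of the factor at $\infty$ on which that factor acts trivially. The exterior power splits according to the number of its $k$ strands in each cluster. Fix one summand, and call $j$ \emph{unmarked} if this number is zero at $a_j^0$. At most $r$ indices are marked.

For $V=\bar\LL$ the diagram is now an external tensor product of arrows. At an unmarked $j$, the arrow is dual to the augmentation $\Lambda[C(j)/Q]\to\Lambda$.

For $V=\LL$, grade $\MM_J$ by the subgroups $H_j\le G$ generated by the outer monodromies within the clusters at the $a_j^0$, and by their products in $\Gamma$. The transition maps preserve these products and can only enlarge the $H_j$. Filter by $\sum_j|H_j|$. The associated graded diagram is a direct sum of external tensor products of arrows. At an unmarked $j$, the arrow is dual to a map from the span of the standard vectors on $v_j$ strands with one block and outer group $H_j$, to the span of the tuples in $R^{v_j}$ generating $H_j$, both with a given product. By Lemma~\ref{span}, this map is onto the $B_{v_j}$-coinvariants.

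\emph{The stalks.} By smooth base change and the K\"unneth formula, each piece of the diagram of stalks is a tensor product of arrows $A_j\to A_j'$ and one further complex, all in nonnegative degrees. Here $A_j$ is the cohomology of the punctured strict henselization of $Y_j$, and $A_j'$ is the cohomology of the local tube in $Y_j'$. That tube is nonempty, because $\Delta(a_j^0,\cdot)\ne0$.

Let $j$ be unmarked. By Lemma~\ref{full}, $H^0(A_j)$ is dual to the $B_{v_j}$-coinvariants. The surjectivity above shows that $H^0(A_j)\to H^0(A_j')$ is injective, even after evaluation at one point of the tube. Hence $\operatorname{fib}(A_j\to A_j')$ lies in positive degrees. If $J\notin\PP$, more than $r$ unmarked indices lie outside $J$, and \eqref{tensor} finishes the proof.
\end{proof}

\subsection{Moving Base Points}

\begin{prop}\label{moving}
Let $J_0\subset J$ both lie in $\PP$, and put $V=\LL_J/\bar\LL_J=(\KK_J\otimes E_J)^\vee$. Then $H^i(T_J,V)^{\mathrm S(J_0)}=0$ for $i<r$.
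\end{prop}

\begin{proof}
Put $n'=n-M|J|\ge n/2$, and let $S^\circ\subset S_J$ be the open set where $x\in U_{n'}$. Braids within blocks act trivially on $V$. By \S\ref{collide}(b), $V$ extends to a local system on $S^\circ$.

Consider a point of $S_J$ with $x\notin\Theta_{n'}$. The proof of Lemma~\ref{chart}, with the $a_j,s_j$ as parameters, gives a smooth chart from the cone over $X_J$ to $(\A^1\times\A^1)^J\times\prod Y_\alpha$. Here $\alpha$ runs over the singular part of $F(x)$. The tube is the preimage of $\{\prod s_j\ne0\}\times\prod Y_\alpha^\circ$, and $V$ is pulled back from $\prod Y_\alpha^\circ$. By K\"unneth, away from $\Theta_{n'}$ the complex $\Psi V$ is the derived direct image of its restriction to $S^\circ$. Since $\Theta_{n'}$ has codimension at least $n/(8d)>r$, the bound on depth shows that $H^i(T_J,V)$ embeds in $H^i(S^\circ,\Psi V)$ for $i<r$.

On $S^\circ$, the $u$th cohomology sheaf of $\Psi V$ is $V\otimes\wedge^u\Lambda^J$. Only $u<r$ matters, and each basis vector of $\wedge^u\Lambda^J$ involves $u$ indices. So it suffices to prove
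\[
H^i(S^\circ/\mathrm S(J_1),V)=0\qquad(i<r)
\]
for every $J_1\subset J$ with $|I\setminus J_1|\le3r$.

By Poincar\'e duality, this asks that $\KK_J\otimes E_J$ have no compactly supported cohomology in the top $r$ degrees. That can be checked on the fibers of the map forgetting the $a_j$ with $j\in J_1$. A nonempty fiber is a colored configuration space of the line, punctured at the zeros of $\Delta(t,x(t))$ and at the remaining $a_j$. The system $E_J$ is constant on it. By \S\ref{collide} we may work over $\C$, where we must show that $\KK_J$ has no homology in degrees below $r$.

Decompose $\KK_J$ according to the set $J_w\subset J$ of blocks that carry a difference $w_g-w_{g'}$. It is enough to show that, on the ordered configuration space, the homology of each summand has no $\mathrm S(J_1\setminus J_w)$-invariants in degrees below $r$.

Suppose that $|J_1\cap J_w|\ge2r$. Fiber over the positions of the other points. The blocks in $J_1\cap J_w$ have central product, so moving them changes no other label. On a fiber, the summand is thus a sum of external tensor powers of local systems. Each of these is the sum-zero part of $\Lambda[R]$, pulled back along a homomorphism from the fundamental group of the punctured plane to $G$. The homomorphism is surjective, since outer groups equal $G$. As $R$ is a single class, there are no invariants or coinvariants, and Lemma~\ref{totaro} applies.

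Otherwise $J_1\setminus J_w$ has at least $Ar$ elements of each color. Move only these points. We are then in the setting of \S\ref{punctured}. The roots are those of $F(x)$, the ghosts are the blocks in $J_w$, and the other blocks are frozen. Any further puncture is frozen with label $1$. The condition on the outer group is automatic. Our summand is a direct summand of the kernel of $\Lambda[\XX]\to\Lambda[\bar\XX]$, so Proposition~\ref{mix} applies.
\end{proof}

\begin{cor}\label{small}
For $k\le r$ and $i<r$, the map $H^i(U_n,\bar\LL_\emptyset)\to H^i(U_n,\LL_\emptyset)$ is an isomorphism.
\end{cor}

\begin{proof}
It is injective, as $\bar\LL_\emptyset$ is a direct summand. For $V=\bar\LL$ and $V=\LL$ consider
\[
H^i(U_n,V_\emptyset)\longrightarrow H^i\Bigl(\holim_{\PP}R\Gamma(T_J,V_J)\Bigr)^{\mathrm S(I)}\longrightarrow H^i\Bigl(\holim_{\PP}R\Gamma(T_J^0,V_J)\Bigr).
\]
By Proposition~\ref{fixed} the composite is an isomorphism. Our map is therefore a retract of the map between the two middle terms, and it suffices to show that the latter is surjective.

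The cohomology of $\holim_\PP R\Gamma(T_J,\LL_J/\bar\LL_J)$ is computed by a spectral sequence with
\[
E_1^{a,i}=\bigoplus_{J_0\subsetneq\dots\subsetneq J_a}H^i(T_{J_a},\LL_{J_a}/\bar\LL_{J_a}),
\]
the sum being over chains in $\PP$. The stabilizer in $\mathrm S(I)$ of such a chain contains $\mathrm S(J_0)$. By Proposition~\ref{moving}, there are no $\mathrm S(I)$-invariants in total degree below $r$. This gives the surjectivity.
\end{proof}

\subsection{Large Exterior Powers}\label{large}

\begin{prop}\label{big}
Let $V$ be $\Lambda$ or $\Lambda[\Omega]$, and let $k\ge r$. Then $H^i(U_n,V\otimes\wedge^k\Perm_N)=0$ for
\[
i<r'=\Bigl\lfloor\frac{r}{d(|R|+2)}\Bigr\rfloor.
\]
\end{prop}

\begin{proof}
Let $K_0$ be the derived direct image of this local system on $\P_n$. Take a generic linear subspace $L$ of dimension $D'=\lceil n/(4d)\rceil-1$. It misses $\Theta_n$. As in Lemma~\ref{lef}, $H^i(\P_n,K_0)$ embeds in $H^i(L,K_0)$ for $i<r'$.

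For each binary form $h\ne0$ of degree $r$, the locus $h\mid F(x)$ has codimension at least $r/d$, by Lemma~\ref{codim}. This remains true inside $L$, for all $h$ at once. Indeed, containing a given variety of dimension $u$ imposes at least $u+1$ conditions on a hyperplane, and $h$ varies in $\P^r$. So a generic hyperplane lowers the bound on the dimension of all these loci as long as that bound is at least $r$. This holds throughout, since $D'\ge2r$.

Over $\P_n\setminus\Theta_n$, the space of pairs $(x,h)$ with $h\in\P^k$ dividing $F(x)$ is finite. The system $\wedge^k\Perm_N$ is the direct image of the sign character on the roots of $h$. Hence $K_0$ is the direct image of a complex $K$ on this space, of depth at least $D$. Let $W$ be the part of the space over $L$. It is projective, $K|_W$ has depth at least $D'$, and the fibers of $W\to\P^k$ have dimension at most $D'-r/d$.

Let $Z\subset W$ be the locus where $h$ vanishes to order $|R|+1$ at each of $r'$ fixed good points. By Lemma~\ref{chart} and \S\ref{collide}(a), a stalk of $K$ on $Z$ is a direct summand of a tensor product of complexes in nonnegative degrees, with one factor for each of these points. By Lemma~\ref{full}, $H^0$ of such a factor consists of vectors in $\Lambda[R^v]$, or in $\Lambda$, on which the braid group of $|R|+1$ consecutive strands acts by the sign character. Every such vector is zero, by the argument of \cite{ES}: in any tuple, two equal entries can be braided next to each other, and then the half twist between them fixes the tuple. So the stalks on $Z$ lie in degrees at least $r'$. Lemma~\ref{lef} applies with $\Theta=\emptyset$ and $c=(|R|+1)r'$.
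\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\varepsilon$ with $\varepsilon n\le r'$ for large $n$. Let $V_0$ be the sum-zero part of $\Z_\ell[\Omega]$. By Corollary~\ref{small} and Proposition~\ref{big}, the reduction of $V_0\otimes\wedge^k\Perm_N$ modulo $\ell$ has no cohomology on $U_n$ in degrees below $\varepsilon n$. The same then holds over $\Z_\ell$ and $\Q_\ell$.
\end{proof}

\section{Counting Conductors}\label{s:arith}

From now on $F$ is a normal form over $\F_q$. We write $C$ for constants depending only on $G,d,m$. We enlarge $q_0$ and shrink $\delta$ as needed.

\subsection{Trace Functions}

For monic squarefree $f$ of degree $N$, put
\[
\mu_k(f)=\sum_{h\mid f,\ \deg h=k}\mu(h)=(-1)^k\operatorname{tr}(\operatorname{Frob}_f,\wedge^k\Perm_N),\qquad
\sigma_k=\sum_{x\in\mathcal A_n}\mu_k(f_x),
\]
with $h$ monic. Then $\mu_0=1$, $\mu_N=\mu$, and
\begin{equation}\label{mangoldt}
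N\cdot\mathbf 1_{\mathrm{irr}}(f)=-\sum_kk\,\mu_k(f).
\end{equation}

\begin{prop}\label{traces}
For $q>q_0$, uniformly in $k$, we have
\[
\sum_{x\in\mathcal A_n}a(f_x)\mu_k(f_x)=c_N\sigma_k+O(q^{(m-\delta)n}).
\]
If $k\ge r$, then $\sigma_k=O(q^{(m-\delta)n})$.
\end{prop}

\begin{proof}
Only the $c_N$ components defined over $\F_q$ have rational points. So $a(f)-c_N$ is the sum, over these components, of the trace functions of the sum-zero parts $V_0$ of the direct images of $\Q_\ell$. Each $V_0\otimes\wedge^k\Perm_N$ is self-dual, pure of weight zero, and of rank at most $(2|R|)^N$. By Theorem~\ref{main} and Poincar\'e duality, its compactly supported cohomology on $U_n$ vanishes in degrees above $2D-\varepsilon n$.

The trace formula, Deligne's bound on weights, and Proposition~\ref{betti} now bound the sum of its trace function over $U_n(\F_q)=\mathcal A_n/\F_q^\times$ by $C^nq^{D-\varepsilon n/2}$. This is $O(q^{(m-\varepsilon/4)n})$ once $q\ge C^{4/\varepsilon}$. The bound on $\sigma_k$ follows in the same way from Proposition~\ref{big}.
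\end{proof}

\subsection{Small Divisors}

Write $|P|=q^{\deg P}$. For all but finitely many $P$, the reduction of $F$ modulo $P$ is normal, and so geometrically irreducible. For these $P$, the Lang--Weil bound and Hensel's lemma give
\[
\rho(P)=|P|^{-1}+O(|P|^{-3/2}),\qquad\rho(P^2)\le C|P|^{-2}.
\]
For all $P$ we have $\rho(P)\le d/|P|<1$, and likewise $\rho_\infty<1$. Define
\[
\Phi(u)=\sum_k\phi_ku^k=\prod_P\bigl(1-\rho(P^2)-(\rho(P)-\rho(P^2))u^{\deg P}\bigr).
\]
Since $\prod_P(1-u^{\deg P}/|P|)=1-u$, the product for $\Phi(u)/(1-u)$ converges absolutely when $|u|<q^{1/2}$. Consequently
\begin{equation}\label{euler}
\phi_0>0,\qquad\phi_k=O(q^{-k/3}),\qquad-(1-\rho_\infty)\sum_kk\phi_k=\mathfrak S(F).
\end{equation}

\begin{lem}\label{sieve}
For $q>q_0$ and $k\le r$ we have $\sigma_k=(1-\rho_\infty)\phi_k\,q^{m(n+1)}+O(q^{(m-\delta)n})$.
\end{lem}

\begin{proof}
By M\"obius inversion,
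\[
\sigma_k=\sum_{\deg h=k}\ \sum_{h'}\mu(h)\mu(h')\,\#\{x:\deg F(x)=N,\ \operatorname{lcm}(h,h'^2)\mid F(x)\},
\]
where $h,h'$ are monic and the entries of $x$ have degree at most $n$.

Fix a degree greater than $n/4$ for $h'$. The solutions $(x,h',h'')$ of $F(x)=h'^2h''$ with $h''\ne0$ form a variety that is quasi-finite over the cone on $\Theta_n$. It has dimension at most $m(n+1)-n/(4d)$ by Lemma~\ref{codim}, and degree at most $C^n$ by B\'ezout's theorem. Each $F(x)$ has at most $2^N$ monic divisors $h$. So the terms with $\deg h'>n/4$ contribute at most $C^nq^{m(n+1)-n/(4d)}$ in total.

If $\deg h'\le n/4$, the modulus has degree at most $n$, and the inner count is exactly
\[
(1-\rho_\infty)\,\rho(\operatorname{lcm}(h,h'^2))\,q^{m(n+1)}.
\]
Summing this expression over all $h$ and $h'$ gives the main term. Extending the sum to $\deg h'>n/4$ costs $O(q^{mn+k}(C/q)^{n/4})$, which is acceptable because $k\le n/20$.
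\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{count}]
Take $k=0$ in Proposition~\ref{traces} and Lemma~\ref{sieve}, and note that $\sigma_0=\#\mathcal A_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CL}]
Take $G=A\rtimes\{\pm1\}$, and let $R$ be the class of involutions. For $f$ of even degree, class field theory shows that $a(f)$ is $|A|$ times the number of surjections $\operatorname{Cl}(\F_q[t,\sqrt f])\to A$. The factor $|A|$ counts the possible images of a fixed involution. Over all $f$ of large even degree the mean number of surjections tends to $1/|A|$, by \cite[\S1.3]{LL1}. So $c_N=1$ for large even $N$, and Theorem~\ref{count} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{prime}]
By \eqref{mangoldt} and Proposition~\ref{traces}, the first sum equals
\[
-\frac{c_N}{N}\sum_{k\le r}k\,\sigma_k+O(Nq^{(m-\delta)n}).
\]
Insert Lemma~\ref{sieve} and complete the sum over $k$ using \eqref{euler}. After decreasing $\delta$, this gives the first formula. The second is the case $k=N$ of Proposition~\ref{traces}.
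\end{proof}

\end{document}
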